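\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

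\title{Integer points near a discriminant hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the integral forms of degree $d\ge 3$ in $n\ge 3$ variables
that have height at most $T$ and lie within relative distance $\eta$
of a singular form. The formula has a power saving and is uniform for
$0\le\eta\le1$. It shows that the condition number of an integral form
follows the continuous law up to size $T^n$, and no further. The same
is proved for hypersurface sections of any smooth projective variety
over $\QQ$ of dimension $n-1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the integral forms that lie on, or close to, a
discriminant hypersurface. Fix a smooth, geometrically irreducible,
closed subvariety $Z\subset\PP^s$ over $\QQ$, of dimension $m\ge2$,
and put $n=m+1$. We identify real forms of degree $d$ in $s+1$
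variables with their coefficient vectors in $\RR^D$, where
$D=\binom{s+d}{d}$. A form is \emph{singular} at $y\in Z(\CC)$ if its
restriction to $Z$ vanishes to order at least two at $y$. Let
$\Sigma\subset\RR^D$ be the set of forms that are singular somewhere
on $Z(\CC)$. The basic example is $Z=\PP^{n-1}$, for which $\Sigma$ is
the zero locus of the discriminant of forms in $n$ variables.

Fix a semialgebraic norm $\|\cdot\|$ on $\RR^D$, such as the
Bombieri--Weyl norm, and write $|\cdot|$ for the sup-norm. For
$0\le\eta\le1$ we put
\[
\cT(T,\eta)=\Big\{F\in\RR^D:\ |F|\le T,\
\min_{G\in\Sigma}\|F-G\|\le\eta\|F\|\Big\}
\]
and
\[
N(T,\eta)=\#\big(\cT(T,\eta)\cap\ZZ^D\big).
\]
In the language of numerical analysis, $N(T,\eta)$ counts the integral
forms of height at most $T$ with condition number at least $1/\eta$.

A first guess is that $N(T,\eta)\sim V(\eta)T^D$, where $V(\eta)$ is
the volume of $\cT(1,\eta)$. We shall see in \S\ref{s:dissect} that
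$V(\eta)\ll\eta$, and that $V(\eta)\asymp\eta$ if
$Z(\RR)\ne\emptyset$. The guess must be corrected when $\eta$ is very
small. For $y\in Z(\QQ)$, the forms that are singular at $y$ make up a
rational subspace $\Lambda_y\subset\Sigma$ of dimension $D-n$. However
small $\eta$ may be, this subspace contributes about $c_yT^{D-n}$
forms, where
\[
c_y=\frac{\vol_{D-n}(\Lambda_y\cap[-1,1]^D)}{\det(\Lambda_y\cap\ZZ^D)}.
\]
We shall prove that no other correction is needed, at any scale.

\begin{theorem}\label{t:main}
Let $d\ge3$. Then the series $c=\sum_{y\in Z(\QQ)}c_y$ converges, and
there exists $\delta>0$ such that
\[
N(T,\eta)=V(\eta)T^D+cT^{D-n}+O\big(T^{D-\delta}(\eta+T^{-n})\big),
\]
uniformly for $T\ge2$ and $0\le\eta\le1$.
\end{theorem}

We have not tried to optimise $\delta$. In the range where the first
term dominates, the proof gives an explicit error term.

\begin{theorem}\label{t:explicit}
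Let $d\ge3$ and $T^{-n}\le\eta\le1$. Then
\[
N(T,\eta)=V(\eta)T^D+O\big(T^{D-1}\eta^{1-1/n}\log(2/\eta)\big).
\]
\end{theorem}

The distribution of condition numbers for continuous data was related
to the volumes of tubes by Demmel \cite{demmel}, who pointed out that
such a model has its limits when the data come from a discrete set.
Castro, Monta\~na, Pardo and San Mart\'in \cite{cmps} took up the
discrete problem for matrices and for polynomial systems, comparing
lattice points with volumes. In our setting a direct comparison of
this kind gives an error $O(T^{D-1})$, which is useful only if
$\eta T\to\infty$. The tail bound of Erg\"ur, Tonelli-Cueto and
Tsigaridas \cite{ett}, for integer polynomials in one variable, stops
at the same scale. For hypersurfaces of non-vanishing curvature, Huang
\cite{huang} has an asymptotic formula down to relative distance
roughly $T^{-2}$. His theorem does not apply to $\Sigma$, which is a
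union of linear spaces. Theorem \ref{t:main} shows that, for forms in
$n$ variables, the continuous model is accurate precisely when
$\eta T^n\to\infty$.

At the other extreme, $\eta=0$, we find that there are
$cT^{D-n}+O(T^{D-n-\delta})$ singular forms. For example, the number
of quaternary cubic forms of height at most $T$ and discriminant zero
is asymptotic to a positive multiple of $T^{16}$. The dimension growth
theorem \cite{salberger} gives only the upper bound $T^{D-2+o(1)}$,
which in this example is $T^{18+o(1)}$. The hypothesis $d\ge3$ is
necessary, since Eskin and Katznelson \cite{ek} have shown that the
number of singular quadratic forms has order $T^{D-n}\log T$. A
different regime, with coefficients $\pm1$ and growing degree, is
treated by Ono and Swaminathan \cite{os}.

Our strategy is to sort the forms according to the singular point of
the nearest member of $\Sigma$. Near a rational point of small height
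we count directly in the lattices $\Lambda_y\cap\ZZ^D$. Elsewhere we
record the singular point only to within a distance $\ve$. This
confines $F$ to a convex body, in which the gradient of $F$ at a given
point is $O(\ve T)$ and the value is $O(\ve^2T)$. Coverings of this
sort go back at least to the work of Elkies \cite{elkies} and
Beresnevich \cite{beresnevich} on rational points near manifolds; see
also Smith \cite{smith}. Our bodies are archimedean analogues of the
conditions modulo $p^2$ in Poonen's arithmetic Bertini theorem
\cite{poonen}.

We need the bodies to contain the expected number of lattice points,
on average, for $\ve$ as small as $T^{-n/2}$. The main observation is
that the error is controlled by the symmetric square of a lattice of
rank $n$. This gives a bound that is just strong enough, apart from a
logarithm, at $\ve=T^{-n/2}$. The cubic terms then provide a power
saving. Non-real singular points are handled in conjugate pairs,
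regarded as real subschemes of length two.

The tools that we need from the geometry of numbers are collected in
\S\ref{s:gon}. The central mean value estimate concerns cubic
polynomials in $m$ variables. We prove a weak form of it in
\S\ref{s:upper}, and add the power saving in \S\ref{s:save}. The
estimate is transferred to $Z$ in \S\ref{s:Z}, and the two theorems
are deduced in \S\ref{s:final}. Implied constants may depend on $Z$,
$d$ and $\|\cdot\|$, and on any parameter that is described as fixed.
The letter $\delta$ denotes a positive constant, at most $1$, which
may change from line to line.

\section{Results from the geometry of numbers}\label{s:gon}

Let $\Gamma$ be a lattice in a real vector space of dimension $b$,
with an arbitrary norm $\|\cdot\|$. Normalise volumes so that $\Gamma$
has covolume $1$, and let $v$ be the volume of the unit ball. The
successive minima $\nu_1\le\dots\le\nu_b$ satisfy
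$\nu_1\cdots\nu_b\asymp v^{-1}$. Moreover $\Gamma$ has a
\emph{reduced basis} $e_1,\dots,e_b$, for which
\begin{equation}\label{eq:reduced}
\Big\|\sum x_ie_i\Big\|\asymp\max_i\nu_i|x_i|,\qquad
\Big\|\sum x_ie_i^*\Big\|^*\asymp\max_i\nu_i^{-1}|x_i|
\end{equation}
for all real $x_i$. Here the stars denote the dual basis and the dual
norm, and the constants depend only on $b$. These facts follow from
Minkowski's second theorem; see Cassels \cite[Chs.~V and VIII]{cassels}.

We define
\begin{equation}\label{eq:Edef}
\cE(T)=\prod_{i=1}^b(1+\nu_i/T)-1.
\end{equation}
It follows from \eqref{eq:reduced} that
\begin{align}
\#\{x\in\Gamma:\|x\|\le T\}&\asymp\prod_i(1+T/\nu_i)
\asymp vT^b(1+\cE(T)),\label{eq:count}\\
\#\{w\in\Gamma^*:\|w\|^*\le1/T\}&\asymp1+\cE(T).\label{eq:dualcount}
\end{align}
In particular, multiplying the radius of a ball by a constant alters
the number of lattice points in it by a bounded factor. Note also that
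$\cE(T)\asymp\nu_b/T$ if $\nu_b\ll T$, and that
\begin{equation}\label{eq:scale}
\cE(T)\le(P/T)\,\cE(P)\qquad(0<P\le T).
\end{equation}

\begin{lemma}\label{l:dav}
Let $S$ be a semialgebraic set of bounded complexity, contained in a
ball $\|x\|\ll T$. Then
\[
\#(S\cap\Gamma)=\vol(S)+O(vT^b\cE(T)).
\]
If $\nu_1\ge1$ and $T\ge1$, the error term is $O(T^{b-1})$.
\end{lemma}

\begin{proof}
In the coordinates given by a reduced basis, $\Gamma=\ZZ^b$ and $S$
lies in a box with sides $O(T/\nu_i)$. By Davenport's principle
\cite{davenport}, in the form given by Barroero and Widmer
\cite[Thm.~1.3]{bw}, the error is at most a constant times the sum of
the volumes of the projections of $S$ to proper coordinate subspaces.
(The zero subspace contributes $1$.) This sum is
\[
\ll\sum_{J\subsetneq\{1,\dots,b\}}\ \prod_{i\in J}\frac{T}{\nu_i}
=\frac{T^b}{\nu_1\cdots\nu_b}\,\cE(T),
\]
which gives both assertions.
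\end{proof}

Our second tool limits the number of integer vectors near a typical
subspace. We give the Grassmannian $\Gr(k,n)$ of $k$-dimensional
subspaces of $\RR^n$ its invariant metric and probability measure.

\begin{lemma}\label{l:grass}
Let $1\le k,r<n$, let $0<\ve\le1$ and let $Y>0$. Consider the set of
$W\in\Gr(k,n)$ for which there are linearly independent
$u_1,\dots,u_r\in\ZZ^n$ with
\[
\prod_{i=1}^r\big(\ve|u_i|+\dist(u_i,W)\big)\le Y.
\]
This set has measure $O(\ve^{-kr}Y^n)$. If $k=1$ and $r\ge2$, its
intersection with any ball of radius $\rho\le1$ has measure
$O(\rho\,\ve^{-r}Y^n)$.
\end{lemma}

\begin{proof}
Let $A_W$ act as multiplication by $\ve$ on $W$, and as the identity
on $W^\perp$. For $U\in\Gr(r,n)$, let $J(W,U)$ be the factor by which
$A_W$ multiplies volumes in $U$. If $U$ is rational, put
$H(U)=\det(U\cap\ZZ^n)$. By Hadamard's inequality, the span $U$ of the
$u_i$ satisfies $H(U)J(W,U)\le Y'$, with $Y'\ll Y$.

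The function $J$ is invariant under simultaneous rotation of $W$ and
$U$. Hence, for any fixed $W_0$,
\begin{multline*}
\sum_{U\text{ rational}}\meas\{W:H(U)J(W,U)\le Y'\}\\
=\int_{\Gr(r,n)}\#\{U\text{ rational}:H(U)\le Y'/J(W_0,U')\}\d U'.
\end{multline*}
Schmidt \cite{schmidt} has shown that there are $O(H^n)$ rational
subspaces with $H(U)\le H$. Thus the integral is
$\ll Y^n\int J(W_0,U')^{-n}\d U'$. The formula of Furstenberg and
Tzkoni \cite{ft} states that, for an ellipsoid $B\subset\RR^n$ centred
at the origin, the mean of $\vol_r(B\cap U')^n$ is a constant multiple
of $\vol_n(B)^r$. We apply this to the inverse image of the unit ball
under $A_{W_0}$, and obtain $\int J(W_0,U')^{-n}\d U'=\ve^{-kr}$. This
proves the first claim.

If $k=1$ then $J(W,U)^2=\ve^2\cos^2\theta+\sin^2\theta$, where
$\theta$ is the angle between $W$ and $U$. Each non-empty set in the
sum above is therefore a tube $\theta\le\theta_0$, with
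$\theta_0\le\pi/2$. It has measure $\asymp\theta_0^{n-r}$, and it
meets a ball of radius $\rho$ in measure
$O(\rho^{r-1}\theta_0^{n-r})$. The second claim follows.
\end{proof}

\section{An upper bound for cubic polynomials}\label{s:upper}

Let $\cP_e$ be the space of real polynomials of degree at most $e$ in
$z_1,\dots,z_m$, where $e\le3$. We write $\cP_e(\ZZ)$ for the lattice
of integral polynomials, and $\cP_e^*(\ZZ)$ for the dual lattice. In
this section and the next we take $k\in\{1,2\}$, $P\ge1$ and
\begin{equation}\label{eq:eps}
\ve=P^{-n/(2k)}.
\end{equation}
The parameter $\xi$ will run over a fixed cube
$\Omega\subset\RR^{km}$. If $k=1$ we write $\xi=(a_1,\dots,a_m)$ and
put $g_j=z_j-a_j$. If $k=2$ we write $\xi=(a_1,b_1,\dots,a_m,b_m)$ and
put
\[
g_1=z_1^2-a_1-b_1z_1,\qquad g_j=z_j-a_j-b_jz_1\quad(2\le j\le m).
\]
In either case the ideal $I=(g_1,\dots,g_m)$ defines a subscheme of
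length $k$.

Consider the polynomials
$z_1^\nu g^\alpha=z_1^\nu g_1^{\alpha_1}\cdots g_m^{\alpha_m}$ with
$0\le\nu<k$, and call $o(\alpha)=\alpha_1+\dots+\alpha_m$ the
\emph{order}. Those of order at least $j$ span $I^j$. Those of degree
at most $e$ form a basis of $\cP_e$, which is related to the monomial
basis by a bounded unitriangular matrix. For
$f=\sum f_{\nu,\alpha}z_1^\nu g^\alpha$ and $i\in\{0,1,2\}$ we put
\[
\|f\|_i=\max_{\nu,\alpha}\ \ve^{-\max\{0,\,i-o(\alpha)\}}|f_{\nu,\alpha}|.
\]
The dual norm is
\[
\|w\|_i^*=\sum_{\nu,\alpha}\ve^{\max\{0,\,i-o(\alpha)\}}
|w(z_1^\nu g^\alpha)|.
\]
Two simple facts will be used repeatedly. Firstly, since
$I^jI^{j'}=I^{j+j'}$, we have
\begin{equation}\label{eq:prod}
\|ff'\|_2\ll\|f\|_1\|f'\|_1,\qquad \|ff'\|_2\ll\|f\|_2\|f'\|_0.
\end{equation}
Secondly,
\begin{equation}\label{eq:int}
\max_{\nu,\alpha}|w(z_1^\nu g^\alpha)|\gg1
\quad\text{for all non-zero }w\in\cP_e^*(\ZZ).
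\end{equation}

Let $E(\xi)$ be the quantity $\cE(P)$ in \eqref{eq:Edef}, formed with
the lattice $\cP_3(\ZZ)$ and the norm $\|\cdot\|_2$. When $k=1$ and
$\omega>0$ we define the major arcs
\[
\fM(\omega)=\{\xi\in\Omega:\ \dist(t\xi,\ZZ^m)\le P^\omega\ve
\text{ for some integer }1\le t\le P^\omega\}.
\]
The following estimate lies at the heart of the paper.

\begin{theorem}\label{t:mean}
With the above notation, the following hold.
\begin{enumerate}
\item[(i)] We have $\int_\Omega E(\xi)\d\xi\ll\log2P$.
\item[(ii)] If $k=2$ then $\int_\Omega E(\xi)\d\xi\ll P^{-\delta}$.
\item[(iii)] If $k=1$ and $\omega>0$ is fixed, then
$\int_{\Omega\setminus\fM(\omega)}E(\xi)\d\xi\ll P^{-\delta}$, with
$\delta$ depending on $\omega$.
\end{enumerate}
\end{theorem}

We prove part (i) here, and the other parts in \S\ref{s:save}. We may
assume that $P$ is large. By \eqref{eq:dualcount} we have
$E(\xi)\ll\#\cW$, where
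\[
\cW=\{w\in\cP_3^*(\ZZ):\|w\|_2^*\le1/P\}.
\]
We shall compare $\cW$ with its quadratic counterpart
\[
\cU=\{u\in\cP_2^*(\ZZ):\|u\|_2^*\le1/P\}.
\]

\subsection{Linear polynomials}

Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of
$\cP_1(\ZZ)$ for the norm $\|\cdot\|_1$. Let $\ell_1,\dots,\ell_n$ be
a reduced basis, with dual basis $u_1,\dots,u_n$. Then
$1\ll\lambda_i\ll\ve^{-1}$, and
$\lambda_1\cdots\lambda_n\asymp\ve^{-k}=P^{n/2}$. We put
\[
\mu_i=\lambda_iP^{-1/2},\qquad
\Psi=\Psi(\xi)=\prod_{i=1}^n\max\{1,\mu_i\}^n,
\]
so that $\mu_1\cdots\mu_n\asymp1$.

Identify $u\in\cP_1^*$ with $(u(1),u(z_1),\dots,u(z_m))\in\RR^n$, and
let $W\in\Gr(k,n)$ be the annihilator of those $g_j$ that are linear.
Thus $W$ is spanned by $(1,a_1,\dots,a_m)$ if $k=1$, and by
$(1,0,a_2,\dots,a_m)$ and $(0,1,b_2,\dots,b_m)$ if $k=2$. The image of
Lebesgue measure on $\Omega$ has bounded density on $\Gr(k,n)$, and
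\begin{equation}\label{eq:ui}
\ve|u_i|+\dist(u_i,W)\asymp\|u_i\|_1^*\asymp\lambda_i^{-1}.
\end{equation}

\begin{lemma}\label{l:Psi}
We have $\meas\{\xi\in\Omega:\Psi\ge X\}\ll X^{-1}$ for $X\ge1$.
Consequently $\int_\Omega\Psi\d\xi\ll\log P$.
\end{lemma}

\begin{proof}
We may suppose that $X$ is large. Then the number $r$ of indices with
$\mu_i>1$ satisfies $1\le r<n$. By \eqref{eq:ui}, Lemma \ref{l:grass}
applies to $u_{n-r+1},\dots,u_n$ with $Y\ll P^{-r/2}X^{-1/n}$. Since
$\ve^{-kr}=P^{rn/2}$, the measure is $O(X^{-1})$. The second claim
follows by dyadic summation, because $\Psi\le P^{O(1)}$.
\end{proof}

\subsection{Counting dual vectors}

The products $\ell_i\ell_j$ with $i\le j$ form a basis of
$\cP_2(\ZZ)$. For $u\in\cU$ it follows from \eqref{eq:prod} that
$u(\ell_i\ell_j)\ll\mu_i\mu_j$. Hence
\begin{equation}\label{eq:U}
\#\cU\ll\prod_{i\le j}(1+\mu_i\mu_j).
\end{equation}

\begin{lemma}\label{l:W}
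We have
\[
\#\cW\ll\#\cU\cdot\prod_{i<n}(1+\lambda_i/P).
\]
If $k=1$ then restriction to $\cP_2$ is injective on the set of
$w\in\cP_3^*(\ZZ)$ with $\|w\|_2^*\le1/3$, and $\#\cW\le\#\cU$.
\end{lemma}

\begin{proof}
Suppose that $k=1$. If $w$ vanishes on $\cP_2$, then
$|w(z^\alpha)|=|w(g^\alpha)|\le\|w\|_2^*$ for each cubic monomial
$z^\alpha$. Hence $w=0$ if $\|w\|_2^*<1$. This proves the injectivity.
Since restriction does not increase the norm, we have $\#\cW\le\#\cU$.

Suppose that $k=2$. Fix an integer $A$ so large that the polynomial
$g_1$ exceeds $1$ at $z_1=A$ and at $z_1=A+1$, for every
$\xi\in\Omega$. Let $h$ be one of $z_1-A$ and $z_1-A-1$. If
$\lambda_n>P$ then $u_n(g_j)\ll1/P$ for $j\ge2$, so that $u_n(1)$ and
$u_n(z_1)$ cannot both vanish, by \eqref{eq:int}. In this case we
choose $h$ with $u_n(h)\ne0$.

For $w\in\cW$, the functional $f\mapsto w(hf)$ on $\cP_2$ is integral
and has norm $O(1/P)$, by \eqref{eq:prod}. There are $O(\#\cU)$
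possibilities for it. On taking differences, it remains to count the
$w\in\cP_3^*(\ZZ)$ with $\|w\|_2^*\le2/P$ that vanish on $h\cP_2$.

Such a $w$ is determined by its restriction to $\cP_1$. Indeed, a
functional that vanishes on $h\cP_2$ and on $\cP_1$ also vanishes on
$z_1\cP_1$ and on $z_1^2\cP_1$. It therefore vanishes on all basis
elements of order at most $1$. If it is integral and has norm
$O(1/P)$, it is zero by \eqref{eq:int}.

Now $g_1\equiv g_0\pmod h$ for a constant $g_0\ge1$, whence
\[
|w(\ell_i)|\le|w(g_1\ell_i)|\ll\|g_1\|_1\|\ell_i\|_1/P\ll\lambda_i/P.
\]
This suffices if $\lambda_n\le P$. Otherwise we use the relation
$\sum_iu_i(h)w(\ell_i)=w(h)=0$, which determines $w(\ell_n)$ in terms
of the other $w(\ell_i)$.
\end{proof}

The next inequality explains our choice of $\Psi$.

\begin{lemma}\label{l:ineq}
We have
\[
\prod_{i\le j}(1+\mu_i\mu_j)\prod_{i<n}(1+\lambda_i/P)\ll\Psi.
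\]
\end{lemma}

\begin{proof}
Choose $x_1\le\dots\le x_n$ with $x_i=\log\mu_i+O(1)$ and
$\sum x_i=0$. Let $J=\{i:x_i>0\}$ and $r=\#J$, and put
\[
S=\sum_{i\in J}x_i=\sum_{j\notin J}|x_j|,\qquad
\sigma_i=\sum_{j\notin J}\min\{x_i,|x_j|\}\quad(i\in J).
\]
Then $\Psi\asymp e^{nS}$, and $\sigma_i\ge\min\{x_i,S\}=x_i$. We
separate the pairs with both indices in $J$ from those with just one,
and find that
\[
\sum_{i\le j}\max\{0,x_i+x_j\}
=(r+1)S+(n-r)S-\sum_{i\in J}\sigma_i
=nS-\sum_{i\in J}(\sigma_i-x_i).
\]
This proves the lemma if $\lambda_n\ll P$. If $\lambda_n/P$ exceeds a
suitable constant, then $x_n\ge|x_j|$ for all $j\notin J$, since
$\lambda_j\gg1$. In this case $\sigma_n=S$, and the first product is
$O(\Psi e^{x_n-S})$. The second product is at most a constant times
$\prod_{i<n}\max\{1,\mu_i\}\ll e^{S-x_n}$.
\end{proof}

On combining \eqref{eq:U} with Lemmas \ref{l:W} and \ref{l:ineq} we
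obtain
\begin{equation}\label{eq:EPsi}
\#\cU\ll\Psi\qquad\text{and}\qquad E(\xi)\ll\#\cW\ll\Psi.
\end{equation}
Part (i) of Theorem \ref{t:mean} now follows from Lemma \ref{l:Psi}.

\section{Obtaining a power saving}\label{s:save}

We now prove parts (ii) and (iii) of Theorem \ref{t:mean}. Put
\[
\beta=\frac1{8n+8}.
\]
The range $\Psi\le P^\beta$ can be handled for both values of $k$ at
once. In the complementary range the two cases need different ideas.

\subsection{Small values of $\Psi$}

\begin{lemma}\label{l:small}
The set on which $\Psi\le P^\beta$ contributes $O(P^{-\beta})$ to
$\int_\Omega E(\xi)\d\xi$.
\end{lemma}

\begin{proof}
Let $\tau=P^{2\beta-1/2}$. Call $\xi$ \emph{bad} if there is a
non-zero $u\in\cP_2^*(\ZZ)$ with $\|u\|_1^*\le\tau$. If $\xi$ is not
bad, then \eqref{eq:reduced} shows that $\cP_2(\ZZ)$ has a basis of
elements $f$ with $\|f\|_1\ll\tau^{-1}$. The products $\ell_if$ span
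$\cP_3$, and when $\Psi\le P^\beta$ they satisfy
\[
\|\ell_if\|_2\ll\lambda_n\tau^{-1}=\mu_nP^{1-2\beta}\le P^{1-\beta}.
\]
Thus $E(\xi)\ll P^{-\beta}$. In view of \eqref{eq:EPsi}, it will be
enough to show that the bad $\xi$ have measure $O(P^{-1/5})$. Observe
that $\tau^{n+1}\ve^{-k}=P^{-1/4}$.

Suppose that $k=2$, and put $t_0=u(1)$ and $t_1=u(z_1)$. These
integers are not both zero, by \eqref{eq:int}, and there are
$O(\tau^2\ve^{-2})$ choices for them. The inequality
$|u(g_j)|\le\tau$ says that $a_jt_0+b_jt_1$ is within $\tau$ of an
integer. These $m$ conditions define a set of measure $O(\tau^m)$,
giving a total of $O(\tau^{n+1}\ve^{-2})$.

Suppose that $k=1$. We may assume that $t=u(1)$ satisfies
$1\le t\le\tau/\ve$. The integers $x=u(z_1)$ and $x'=u(z_1^2)$ satisfy
$x\ll t$ and
\[
tx'-x^2=t\,u(g_1^2)-u(g_1)^2\ll\tau t.
\]
We claim that there are at most $K(1+\tau K)P^{o(1)}$ pairs $(t,x)$
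with $K\le t<2K$. If $x'\ne0$ we choose $x$ and $tx'-x^2$, and use the
divisor bound. If $x'=0$ we have $x^2\ll\tau K$, and the claim is
clear. Each pair confines $a_1$ to an interval of length $O(\tau/K)$,
and each other $a_j$ to a set of measure $O(\tau)$. On summing over
dyadic $K$ we obtain a total of at most
$(\tau^m+\tau^{n+1}\ve^{-1})P^{o(1)}$, which is $O(P^{-1/5})$.
\end{proof}

\subsection{The case $k=2$}

Here the saving comes from an average over $a_1$ and $b_1$. The norm
$\|\cdot\|_1$ on $\cP_1$ does not involve these two parameters. Hence
$\lambda_i$ and $\Psi$ are independent of them, and we may choose the
$\ell_i$ and $u_i$ to be so too.

Assume that $\Psi>P^\beta$, and let $r$ be the number of indices with
$\mu_i>P^{\beta/n^2}$. Then $1\le r<n$ and
\[
\Psi\le P^\beta\prod_{i>n-r}\mu_i^n.
\]
Put $\theta=\ve^{1/4}=P^{-n/16}$. We distinguish two cases.

Suppose firstly that $|u_i|\le\theta/(\ve\lambda_i)$ for every
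$i>n-r$. Then \eqref{eq:ui} gives
$(\ve/\theta)|u_i|+\dist(u_i,W)\ll\lambda_i^{-1}$ for these $i$. We
apply Lemma \ref{l:grass} with $\ve/\theta$ in place of $\ve$. It
shows that the $\xi$ of this kind with $\Psi\ge X$ have measure
\[
\ll\max_{1\le r<n}(\theta/\ve)^{2r}P^{-rn/2}P^\beta X^{-1}
\le\theta^2P^\beta X^{-1}.
\]
By \eqref{eq:EPsi}, their contribution to the integral is
$O(\theta^2P^\beta\log P)=O(P^{-1/4})$.

Suppose secondly that $|u_i|>\theta/(\ve\lambda_i)$ for some $i>n-r$.
Put $t_0=u_i(1)$ and $t_1=u_i(z_1)$. We have $|u_i|\ge1$ and
$u_i(g_j)\ll P^{-1/2}$ for $j\ge2$, so that
$\max\{|t_0|,|t_1|\}\asymp|u_i|$. When $g_1$ is expressed in the basis
$\ell_j\ell_{j'}$, the coefficient of $\ell_i^2$ is
\[
\kappa=t_1^2-a_1t_0^2-b_1t_0t_1.
\]
The pairs $(a_1,b_1)$ with $|\kappa|\le\theta|u_i|^2$ have measure
$O(\theta)$. Indeed there are none if $|t_0|/|u_i|$ is less than a
suitable constant, and otherwise $a_1$ lies in an interval of length
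$O(\theta)$. By Lemma \ref{l:Psi} such pairs contribute
$O(\theta\log P)$ to the integral.

For the remaining pairs we improve on \eqref{eq:U}. Every $u\in\cU$
satisfies $|u(g_1)|\le1/(\ve P)$. Once the other values
$u(\ell_j\ell_{j'})$ have been chosen, this restricts $u(\ell_i^2)$ to
an interval of length
\[
\ll\frac1{\ve P|\kappa|}\ll\frac{\ve\lambda_i^2}{\theta^3P}
=\theta\mu_i^2.
\]
Hence the factor $1+\mu_i^2$ in \eqref{eq:U} may be replaced by
$1+\theta\mu_i^2$. Lemmas \ref{l:W} and \ref{l:ineq} then give
$E(\xi)\ll(P^{-2\beta/n^2}+\theta)\Psi$. An application of Lemma
\ref{l:Psi} completes the proof of part (ii) of Theorem \ref{t:mean}.

\subsection{The case $k=1$}

We shall show that \eqref{eq:EPsi} can be nearly sharp only if each
$a_j$ is close to an algebraic number of small height. The argument is
in the spirit of those used by Davenport and Schmidt \cite{ds} to
produce algebraic numbers from approximate geometric progressions.
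Let $b=\dim\cP_2$, fix $\gamma$ with $0<\gamma\le\beta/(b^2+b+1)$, and
put
\[
M=P^\gamma,\qquad H=M^{b^2+b}.
\]

\begin{lemma}\label{l:alg}
Suppose that $k=1$, that $\Psi>P^\beta$ and that $\#\cW\ge\Psi/M$.
Then for each $j$ there is a non-zero integral polynomial $p$, of
degree at most $b$ and with coefficients $O(H)$, such that
$|p(a_j)|\le P^{-1/4}$.
\end{lemma}

We postpone the proof, and first deduce part (iii) of Theorem
\ref{t:mean}. The $\xi$ with $\#\cW<\Psi/M$ contribute
$O(M^{-1}\log P)$, by Lemma \ref{l:Psi}. In the situation of Lemma
\ref{l:alg}, each $a_j$ is within $\rho=P^{-1/(4b)}$ of a complex root
of the corresponding polynomial. Thus $\xi$ lies in one of
$O(H^{m(b+1)})$ cubes of side $2\rho$.

Let $B$ be such a cube, and let $X\ge P^\beta$. We claim that
\begin{equation}\label{eq:local}
\meas\{\xi\in(B\cap\Omega)\setminus\fM(\omega):X\le\Psi<2X\}
\ll(\rho+P^{-\omega}\log P)X^{-1}.
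\end{equation}
Let $r$ be the number of indices with $\mu_i>1$. If $r\ge2$ we argue
as in Lemma \ref{l:Psi}, using the second part of Lemma \ref{l:grass}.
This gives a measure $O(\rho X^{-1})$.

If $r=1$ then $\lambda_n\asymp L$, where $L=P^{1/2}X^{1/n}$. Put
$K=1/(\ve L)$. By \eqref{eq:int} and \eqref{eq:ui}, the integer
$t=|u_n(1)|$ satisfies
\[
1\le t\ll K,\qquad\dist(t\xi,\ZZ^m)\ll L^{-1}=K\ve.
\]
Since $\xi\notin\fM(\omega)$, we must have $K\gg P^\omega$. For a
given $t$, the admissible $\xi\in B$ have measure
$O((\rho+t^{-1})L^{-m})$. The total measure is therefore
\[
\ll KL^{-m}(\rho+K^{-1}\log P).
\]
As $KL^{-m}=\ve^{-1}L^{-n}=X^{-1}$, this proves \eqref{eq:local}.

We now sum over the cubes and over dyadic $X$, using \eqref{eq:EPsi}.
Together with Lemma \ref{l:small}, this yields
\[
\int_{\Omega\setminus\fM(\omega)}E(\xi)\d\xi\ll
P^{-\beta}+M^{-1}\log P+H^{m(b+1)}(\rho+P^{-\omega})(\log P)^2.
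\]
Part (iii) follows on taking $\gamma$ sufficiently small in terms of
$n$ and $\omega$.

It remains to prove Lemma \ref{l:alg}. We first show that, under its
hypotheses, every very short functional on $\cP_2$ has a small
multiple that extends to a short functional on $\cP_3$. For the rest
of this section we abbreviate $\|\cdot\|_2^*$ to $\|\cdot\|$.

\begin{lemma}\label{l:lift}
Assume the hypotheses of Lemma \ref{l:alg}, and let $v\in\cP_2^*(\ZZ)$
satisfy $P\|v\|\le M^{-3/2}$. Then there exist $w\in\cP_3^*(\ZZ)$ and
an integer $q$ such that
\[
w|_{\cP_2}=qv,\qquad 1\le q\ll M,\qquad\|w\|\ll M\|v\|.
\]
\end{lemma}

\begin{proof}
We may assume that $\sigma=P\|v\|$ is non-zero. Let $\Gamma$ be the
lattice of $w\in\cP_3^*(\ZZ)$ with $w|_{\cP_2}\in\ZZ v$, and let $R$
be the number of its elements with $\|w\|\le2/P$.

Consider the functionals $w|_{\cP_2}+xv$, for $w\in\cW$ and integers
$0\le x\le1/\sigma$. There are at least $\Psi/(M\sigma)$ pairs
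$(w,x)$. The functionals have norm at most $2/P$, and so take
$O(\Psi)$ values, by \eqref{eq:EPsi}. Some value therefore arises from
$\gg1/(M\sigma)$ pairs, necessarily with distinct $w$. On taking
differences we find that $R\gg1/(M\sigma)\ge M^{1/2}$.

Suppose that the second minimum of $\Gamma$ were at most $2/P$. Then
the product formula in \eqref{eq:count} would show that $\Gamma$ has
$\gg P^2R$ elements of norm at most $1/3$. By Lemma \ref{l:W} these
have distinct restrictions to $\cP_2$. The restrictions are multiples
of $v$ of norm at most $1/3$, of which there are $O(P/\sigma)$. This
would give $P\ll M$, a contradiction.

Hence the $R$ elements are all multiples of a single $w\in\Gamma$, and
\[
\|w\|\ll(PR)^{-1}\ll M\|v\|.
\]
Write $w|_{\cP_2}=qv$. Then $q\ne0$ by Lemma \ref{l:W}, and
$|q|\le\|w\|/\|v\|\ll M$. We can arrange that $q>0$ by changing the
sign of $w$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:alg}]
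Let $v_0$ be a shortest non-zero element of $\cP_2^*(\ZZ)$. We have
$\#\cU\ge\#\cW\ge P^\beta/M\ge H$, and so \eqref{eq:count} shows that
$P\|v_0\|\ll M^{-b-1}$.

Fix $j$. We define $v_1,\dots,v_b\in\cP_2^*(\ZZ)$ inductively, with
$\|v_i\|\ll M^i\|v_0\|$. Given $v_i$ with $i<b$, we have
$P\|v_i\|\ll M^{-2}$. Let $w_i$ and $q_i$ be provided by Lemma
\ref{l:lift}, and put
\[
v_{i+1}(f)=w_i(z_jf)\qquad(f\in\cP_2).
\]
By \eqref{eq:prod} we have $\|v_{i+1}\|\ll\|w_i\|\ll M\|v_i\|$, as
required. Note also that $\|w_i\|\ll1/P$.

Since $v_0$ is a shortest vector, the coordinates of $v_0,\dots,v_b$
in a reduced basis of $\cP_2^*(\ZZ)$ are $O(M^b)$. Cramer's rule
therefore gives a non-trivial relation
\begin{equation}\label{eq:rel}
t_0v_0+\dots+t_bv_b=0,\qquad t_i\in\ZZ,\quad t_i\ll M^{b^2}.
\end{equation}
We take $p(z)=\sum_{i=0}^bt_iq_0\cdots q_{i-1}z^i$. This is non-zero
and has coefficients $O(H)$.

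For $v\in\cP_2^*$ write $\phi(v)=(v(1),v(g_1),\dots,v(g_m))$. As
$z_j=a_j+g_j$, we have
\[
v_{i+1}(1)=q_i\big(a_jv_i(1)+v_i(g_j)\big),\qquad
v_{i+1}(g_l)=q_ia_jv_i(g_l)+w_i(g_jg_l),
\]
where $w_i(g_jg_l)\ll1/P$. In other words,
\[
\phi(v_{i+1})=q_i(a_j+S)\phi(v_i)+O(1/P),
\]
where $S(x_0,\dots,x_m)=(x_j,0,\dots,0)$, so that $S^2=0$. We iterate
this and substitute into \eqref{eq:rel}, obtaining
\[
\big(p(a_j)+p'(a_j)S\big)\phi(v_0)\ll H/P.
\]
On applying $p(a_j)-p'(a_j)S$ we deduce that
$p(a_j)^2\phi(v_0)\ll H^2/P$. Finally, $v_0$ is $O(1/P)$ on the basis
elements of order $2$, so that $|\phi(v_0)|\gg1$ by \eqref{eq:int}.
Thus $p(a_j)\ll HP^{-1/2}\le P^{\beta-1/2}$, which suffices.
\end{proof}

\section{Passing to the variety $Z$}\label{s:Z}

For $k\in\{1,2\}$, let $\cH_k$ be the set of real points of the
Hilbert scheme of length $k$ subschemes of $Z$. This Hilbert scheme is
smooth and projective of dimension $km$. We may therefore regard
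$\cH_k$ as a compact algebraic submanifold of a Euclidean space, with
the induced metric and measure. In particular $\cH_1=Z(\RR)$, which
may be empty.

Let $\xi\in\cH_k$ have ideal sheaf $\mathcal I_\xi\subset\mathcal O_Z$.
We write $\Lambda'_\xi$ for the space of real forms of degree $d$ that
vanish on $\xi$, and $\Lambda_\xi$ for the space of those that vanish
modulo $\mathcal I_\xi^2$. A real form that is singular at a non-real
point is also singular at the conjugate point. Hence $\Sigma$ is the
union of the $\Lambda_\xi$, for $\xi\in\cH_1\cup\cH_2$.

With $\ve$ as in \eqref{eq:eps}, we define a norm on $\RR^D$ by
\[
\|F\|_\xi=\max\big\{|F|,\ \ve^{-1}\dist(F,\Lambda_\xi),\
\ve^{-2}\dist(F,\Lambda'_\xi)\big\}.
\]
Let $\cE(\xi;T)$ be given by \eqref{eq:Edef}, for the lattice $\ZZ^D$
and this norm. When $k=1$, let $\fN(Q)$ be the set of $\xi\in\cH_1$
that lie within $Q\ve$ of a point $y\in Z(\QQ)$ of height $H(y)\le Q$.
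This section is devoted to the following two results.

\begin{lemma}\label{l:taylor}
The unit ball of $\|\cdot\|_\xi$ has volume $\asymp\ve^{k(n+1)}$. If
$\xi,\xi'\in\cH_k$ are at distance $O(\ve)$ and $G\in\Lambda_{\xi'}$,
then $\|G\|_\xi\ll|G|$.
\end{lemma}

\begin{lemma}\label{l:meanZ}
For $P\ge1$ we have
\[
\int_{\cH_1}\cE(\xi;P)\d\xi\ll\log2P,\qquad
\int_{\cH_2}\cE(\xi;P)\d\xi\ll P^{-\delta}.
\]
Moreover, for each fixed $\omega>0$ there is a $\delta>0$ such that
\[
\int_{\cH_1\setminus\fN(P^\omega)}\cE(\xi;P)\d\xi\ll P^{-\delta}.
\]
\end{lemma}

Both will be proved in local coordinates. Given $\xi_0\in\cH_k$,
choose linearly independent integral linear forms $L_0,\dots,L_s$ with
the following properties. The form $L_0$ does not vanish at any point
of $\xi_0$. Any $m$ of the ratios $L_1/L_0,\dots,L_s/L_0$ define a map
from $Z$ to $\mathbb A^m$ that is \'etale at the points of $\xi_0$.
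Each ratio embeds $\xi_0$ in $\mathbb A^1$. These are non-empty
Zariski open conditions, so that such a choice is possible.

Select $m$ of the ratios, call them $z_1,\dots,z_m$, and let $\pi$ be
the resulting map. For $\xi$ near $\xi_0$, it carries $\xi$
isomorphically to a subscheme with ideal $I=(g_1,\dots,g_m)$, as in
\S\ref{s:upper}. We denote the parameter of this ideal by
$\pi(\xi)\in\RR^{km}$. Since $\pi$ is \'etale, it identifies the formal
neighbourhoods of $\xi$ and of its image. It follows that
$\xi\mapsto\pi(\xi)$ is a diffeomorphism near $\xi_0$, and that
$\mathcal O_Z/\mathcal I_\xi^2\cong\RR[z_1,\dots,z_m]/I^2$. Thus every
form has a unique expansion
\[
F/L_0^d\equiv r_0+r_1g_1+\dots+r_mg_m\pmod{\mathcal I_\xi^2},
\]
in which each $r_j=r_j(F,\xi)$ is a polynomial in $z_1$ of degree less
than $k$. Its coefficients are linear in $F$ and smooth in $\xi$. The
space $\Lambda'_\xi$ is given by $r_0=0$, and $\Lambda_\xi$ by
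$r_0=\dots=r_m=0$.

As $d\ge3$, the map $f\mapsto L_0^df(z_1,\dots,z_m)$ embeds $\cP_3$ in
$\RR^D$, and $\cP_3(\ZZ)$ in $\ZZ^D$. The polynomials $r_jg_j$ have
degree at most $3$, so that $F\mapsto(r_0,\dots,r_m)$ is already
surjective on $\cP_3$. On a small compact neighbourhood of $\xi_0$ we
therefore have
\begin{equation}\label{eq:equiv}
\|F\|_\xi\asymp\max\big\{|F|,\ \ve^{-2}|r_0|,\
\ve^{-1}|r_1|,\dots,\ve^{-1}|r_m|\big\}.
\end{equation}
In particular the restriction of $\|\cdot\|_\xi$ to $\cP_3$ is
equivalent to the norm $\|\cdot\|_2$ attached to $\pi(\xi)$. We take
the neighbourhood small enough for all this to hold for every
selection $\pi$. Finitely many such neighbourhoods have interiors that
cover $\cH_k$, and we refer to them as \emph{charts}.

\begin{proof}[Proof of Lemma \ref{l:taylor}]
By \eqref{eq:equiv} the volume has order
$\ve^{2k+km}=\ve^{k(n+1)}$. For the second assertion we may assume
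that $\ve$ is small, and hence that $\xi$ and $\xi'$ lie well inside
a common chart. Let $g'_j$ be the generators attached to $\xi'$. Then
$G/L_0^d=\sum h_{ij}g'_ig'_j$, with functions $h_{ij}$ that are regular
at the points of $\xi'$. Modulo $\mathcal I_\xi$ we have
$g'_i\equiv g'_i-g_i$, and the coefficients of $g'_i-g_i$ are
$O(\dist(\xi,\xi'))$. It follows that $r_0(G,\xi)$, as a function of
$\xi$, vanishes at $\xi'$ together with its first derivatives. The
other $r_j(G,\xi)$ also vanish at $\xi'$. All derivatives of order at
most two are $O(|G|)$, so that Taylor's theorem gives
$r_0\ll\ve^2|G|$ and $r_j\ll\ve|G|$. We conclude by
\eqref{eq:equiv}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:meanZ}]
We begin by showing that
\begin{equation}\label{eq:compare}
\cE(\xi;P)\ll E(\pi(\xi))
\end{equation}
on each chart, for every selection $\pi$. Let $\nu\gg1$ be the largest
minimum of $\cP_3(\ZZ)$ for the norm $\|\cdot\|_2$.

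Suppose that $\nu\le P$. For each standard basis vector $F$ of $\ZZ^D$
there is an $f\in\cP_3$, with bounded coefficients, such that
$F-f\in\Lambda_\xi$. There is then an $f'\in\cP_3(\ZZ)$ with
$\|f-f'\|_\xi\ll\nu$, whence $\|F-f'\|_\xi\ll\nu$. The vectors $F-f'$,
together with a reduced basis of $\cP_3(\ZZ)$, span $\RR^D$. Thus all
the minima of $\ZZ^D$ are $O(\nu)$, and
$\cE(\xi;P)\ll\nu/P\le E(\pi(\xi))$.

Suppose that $\nu>P$, so that $E(\pi(\xi))\ge1$. Put $D_0=\dim\cP_3$.
The integral forms with $\|F\|_\xi\le P$ lie in $O(P^{D-D_0})$ cosets
of $\cP_3(\ZZ)$. On taking differences and using \eqref{eq:count}, we
see that each coset contains $O(\ve^{k(n+1)}P^{D_0}E(\pi(\xi)))$ of
them. A second application of \eqref{eq:count}, this time to $\ZZ^D$,
gives \eqref{eq:compare}.

The first two bounds now follow from parts (i) and (ii) of Theorem
\ref{t:mean}. For the third we may assume that $P$ is large. Let
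$\omega_0>0$ be small, and suppose that $\pi(\xi)\in\fM(\omega_0)$ for
every selection $\pi$ on a given chart. Then each ratio
$(L_i/L_0)(\xi)$ is within $O(P^{\omega_0}\ve)$ of a fraction with
denominator at most $P^{\omega_0}$. Hence $\xi$ is within
$O(P^{\omega_0}\ve)$ of a point $y\in\PP^s(\QQ)$ of height
$O(P^{s\omega_0})$. Let $\y$ be a primitive integer vector
representing $y$. If $\Phi$ belongs to a fixed finite set of integral
forms defining $Z$, then $\Phi(\y)\ll P^{O(\omega_0)}\ve$. Taking
$\omega_0$ small enough, we deduce that $y\in Z(\QQ)$, and that
$\xi\in\fN(P^\omega)$.

Thus each $\xi\notin\fN(P^\omega)$ has $\pi(\xi)\notin\fM(\omega_0)$
for some $\pi$. We finish by combining \eqref{eq:compare} with part
(iii) of Theorem \ref{t:mean}.
\end{proof}

\section{The asymptotic formula}\label{s:final}

\subsection{A dissection into cells}\label{s:dissect}

For each $F\in\RR^D$ choose a form $G_F\in\Sigma$ that minimises
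$\|F-G_F\|$, and a point $\xi_F\in\cH_1\cup\cH_2$ with
$G_F\in\Lambda_{\xi_F}$. We take $\xi_F\in\cH_1$ whenever $G_F$ has a
real singular point. By semialgebraic choice \cite[Ch.~6]{vdd}, we may
suppose that $G_F$ and $\xi_F$ are semialgebraic functions of $F$.

For each $k\in\{1,2\}$ we define
\[
\ve=\ve_k=\max\{\eta^{1/2},T^{-n/(2k)}\},
\]
and we define $P=P_k$ by \eqref{eq:eps}. Then $1\le P_1\le P_2\le T$
and
\begin{equation}\label{eq:P}
P_k^{-n}=\ve_k^{2k}=\max\{\eta^k,T^{-n}\}.
\end{equation}
A grid of half-open cubes of side $\ve$ divides $\cH_k$ into non-empty
\emph{cells} $C$. Let $C^+$ be the set of points of $\cH_k$ within
$\ve$ of $C$. The sets $C^+$ have measure $\asymp\ve^{km}$, and each
point lies in $O(1)$ of them. We partition $\cT(T,\eta)$ into the sets
\[
\cT_C=\{F\in\cT(T,\eta):\xi_F\in C\},
\]
which are semialgebraic of bounded complexity.

If $F\in\cT_C$ then $|F-G_F|\ll\eta T\le\ve^2T$. Lemma \ref{l:taylor}
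therefore shows that $\|F\|_\xi\ll T$ for every $\xi\in C^+$. In
particular
\begin{equation}\label{eq:vol}
\vol(\cT_C)\ll\ve^{k(n+1)}T^D.
\end{equation}
Moreover, Lemma \ref{l:dav} and \eqref{eq:scale} give
\[
\#(\cT_C\cap\ZZ^D)-\vol(\cT_C)\ll\ve^{k(n+1)}T^{D-1}P\,\cE(\xi;P).
\]
We average this over $\xi\in C^+$ and use \eqref{eq:P}, to obtain
\begin{equation}\label{eq:cell}
\#(\cT_C\cap\ZZ^D)-\vol(\cT_C)\ll
T^{D-1}P^{1-n}\int_{C^+}\cE(\xi;P)\d\xi.
\end{equation}

On summing \eqref{eq:cell} over all cells, we deduce from Lemma
\ref{l:meanZ} that
\[
N(T,\eta)-V(\eta)T^D\ll T^{D-1}\big(P_1^{1-n}\log2P_1+P_2^{1-n}\big).
\]
If $\eta\ge T^{-n}$ then $P_1=\eta^{-1/n}$, and Theorem
\ref{t:explicit} follows.

We can also justify the earlier remarks about $V(\eta)$. For $\eta>0$,
summing \eqref{eq:vol} with $T$ large gives $V(\eta)\ll\eta$. If
$Z(\RR)\ne\emptyset$, there is a real form $G$ with $|G|=1/2$ that has
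a non-degenerate singularity at a real point of $Z$. By the implicit
function theorem $\Sigma$ contains a smooth piece of hypersurface
through $G$, and so $V(\eta)\gg\eta$.

\subsection{The contribution of rational points}

We now consider the range $\eta\le T^{-9n/10}$. Write
\[
c(Q)=\sum_{\substack{y\in Z(\QQ)\\H(y)\le Q}}c_y.
\]

\begin{lemma}\label{l:together}
For each sufficiently small fixed $\omega>0$ there is a $\delta>0$
such that
\[
N(T,\eta)=V(\eta)T^D+c(T^\omega)T^{D-n}
+O\big(T^{D-\delta}(\eta+T^{-n})\big)
\]
for $0\le\eta\le T^{-9n/10}$.
\end{lemma}

\begin{proof}
We may assume that $T$ is large. Put $Q=T^\omega$, and call a cell
$C\subset\cH_1$ \emph{major} if $C^+$ meets $\fN(Q)$. Since
$\fN(P_1^\omega)\subset\fN(Q)$, Lemma \ref{l:meanZ} shows that the
errors \eqref{eq:cell} for all the other cells, in $\cH_1$ and in
$\cH_2$, add up to
\[
\ll\sum_{k=1}^2T^{D-1}P_k^{1-n-\delta}
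\le\sum_{k=1}^2T^{D-\delta}P_k^{-n}
\ll T^{D-\delta}(\eta+T^{-n}).
\]

For the rest of the proof $k=1$, and $\ve\le T^{-27/20}$ because
$n\ge3$. There are $O(Q^{s+1})$ rational points of height at most $Q$,
and hence $O(Q^{s+1+m})$ major cells. By \eqref{eq:vol}, the
corresponding sets $\cT_C$ have total volume
$O(Q^{s+1+m}\ve^m\cdot\ve^2T^D)$. This is acceptable if $\omega$ is
small. It remains to count the integral forms in these sets.

Let $F$ be such a form. Then $\xi_F$ is within $O(Q\ve)$ of a point
$y\in Z(\QQ)$ with $H(y)\le Q$, represented by a primitive vector
$\y$. We claim that $F\in\Lambda_y$. By the Jacobian criterion, the
condition for a form to be singular at a point of $Z$ is the vanishing
of finitely many fixed integral polynomials $\Theta$, each linear in
the form and homogeneous in the point. They vanish at $(G_F,\xi_F)$.
Hence
\[
\Theta(F,\y)\ll Q^{O(1)}(\eta+\ve)T\ll T^{O(\omega)-7/20}.
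\]
If $\omega$ is small, the integers $\Theta(F,\y)$ must be zero, and the
claim follows.

The required number is therefore at most
\[
\sum_{H(y)\le Q}\#\{F\in\Lambda_y\cap\ZZ^D:|F|\le T\},
\]
and it is at least
\[
\sum_{H(y)\le Q}\#\{F\in\Lambda_y\cap\ZZ^D:|F|\le T,\ \xi_F=y\}.
\]
The linear system $\Lambda_y$ has no base point other than $y$. By
Bertini's theorem its general member is singular only at $y$, so that
the condition $\xi_F=y$ removes a set of measure zero from
$\Lambda_y$. The complexity of this condition is bounded independently
of $y$. We may now apply Lemma \ref{l:dav} to $\Lambda_y\cap\ZZ^D$,
whose minima for the sup-norm are at least $1$. In both sums the
summand is $c_yT^{D-n}+O(T^{D-n-1})$, uniformly in $y$. The major
cells therefore contain
\[
c(Q)T^{D-n}+O(Q^{s+1}T^{D-n-1})
\]
integral forms, which proves the lemma.
\end{proof}

\subsection{Completion of the proof}

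We apply Lemma \ref{l:together} with $\eta=0$, once with $\omega$ and
once with $\omega/2$. A comparison of the two formulae shows that
\[
c(Q^2)-c(Q)\ll Q^{-\delta}
\]
for all $Q\ge2$, with some $\delta>0$. The terms $c_y$ are positive,
and so summation over $Q,Q^2,Q^4,\dots$ shows that the series $c$
converges, with $c-c(Q)\ll Q^{-\delta}$. We may thus replace
$c(T^\omega)$ by $c$ in Lemma \ref{l:together}. This proves Theorem
\ref{t:main} for $\eta\le T^{-9n/10}$.

If $\eta>T^{-9n/10}$, the error term in Theorem \ref{t:explicit} is
$O(\eta T^{D-1/10}\log T)$, while $cT^{D-n}\ll\eta T^{D-n/10}$. Hence
Theorem \ref{t:main} holds in this range too.

\end{document}
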